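\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx,float,cite,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\begin{document}

\title{Vanishing diffusion limit and sharp convergence rates for the stable Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the incompressible porous media equation with diffusivity $\kappa$ and discontinuous two-phase data, the heavier fluid lying below a smooth periodic graph of arbitrary size. In two dimensions we prove that, as $\kappa\to0$, the solutions converge to the classical Muskat solution for as long as that solution is a smooth graph. In higher dimensions the same holds on a time interval independent of $\kappa$. Vanishing diffusion is therefore a selection principle in the stable regime. The $L^q$ error is exactly of order $(\kappa t)^{1/(2q)}$, and the density has a complete expansion in powers of $\sqrt{\kappa t}$. The leading term is a Prandtl-type shear layer, which we show cannot become singular in two dimensions. The proofs use the inverse map of the stratification, hypoelliptic estimates at points where the shear degenerates, and an energy estimate for the displacement of the level sets.
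\end{abstract}

\noindent\textbf{Keywords.} Muskat problem; porous media; vanishing diffusion; selection principle; transition layer.

\noindent\textbf{2020 Mathematics Subject Classification.} 35B25, 35Q35, 35R35, 76D50, 76S05.

\section{Introduction}

The Muskat problem \cite{Mus} describes a sharp interface between two fluids in a porous medium. In one of its main applications, the contact of fresh and salt groundwater, the fluids are miscible. The interface then stands for a thin diffusive layer, and the sharp model is obtained by formally setting the diffusivity to zero.

This paper justifies that step when the heavier fluid lies below. We determine which solution is selected in the limit, the structure of the layer, and the size of the error.

Let $d\ge2$ and $\Omega=\T^{d-1}\times\R$, with coordinates $(x,y)$ and upward unit vector $e$. For $\kappa>0$, the density, velocity and pressure satisfy
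\begin{equation}\label{ipm}
\left\{\begin{aligned}
&\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho,\\
&u=-\nabla p-\rho e,\qquad \dv u=0,\\
&\rho|_{t=0}=\one_{\{y<h_0(x)\}}.
\end{aligned}\right.
\end{equation}
The fluid is at rest at infinity, so $u=-\mathbb P((\rho-\one_{\{y<0\}})e)$, where $\mathbb P$ is the Leray projection on $L^2(\Omega)$. The maximum principle and the energy method give a unique global solution $(\rho^\kappa,u^\kappa)$ with $0\le\rho^\kappa\le1$, $\rho^\kappa-\one_{\{y<0\}}\in C_tL^2$ and $\nabla\rho^\kappa\in L^2_{t,\mathrm{loc}}L^2$.

For $\kappa=0$, system \eqref{ipm} is the incompressible porous media equation (IPM). A density $\rho^0=\one_{\{y<h(t,x)\}}$, with Darcy velocity $u^0$, solves it when $h(0)=h_0$ and
\begin{equation}\label{muskat}
\partial_th=N\cdot u^0|_{y=h},\qquad N:=(-\nabla h,1).
\end{equation}
This is the stable Muskat equation. It is locally well posed; see \cite{CG,MM}.

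Well-posedness of \eqref{muskat} does not identify the limit of \eqref{ipm}, because bounded weak solutions of IPM are not unique \cite{CoFG,Sz}. Castro, C\'ordoba and Faraco \cite{CCF} and F\"orster and Sz\'ekelyhidi \cite{FS} constructed infinitely many mixing solutions from interface data. These exist even for inclined interfaces in the \emph{stable} regime, where they compete with the classical solution. Otto \cite{Otto} proposed a selection through a relaxed gradient flow, and Castro, Faraco and Gebhard \cite{CFG} developed it for unstable analytic interfaces. They list vanishing diffusion among the selection criteria for IPM that remain to be investigated. Menon and Otto \cite{MO} proved bounds on the mixing zone of the diffusive system in the unstable regime. Van Duijn and Peletier \cite{vDP} studied a self-similar boundary-layer model of the fresh--salt transition. We know of no previous proof that \eqref{ipm} converges to \eqref{muskat} for a curved interface, even for small data or short time.

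The closest rigorous analogue is Sueur's expansion in powers of $\sqrt{\nu t}$ for viscous vortex patches \cite{Sueur}, where the limiting velocity is Lipschitz. The Muskat velocity is instead a vortex sheet. Thus $\nabla\rho^\kappa$ and $\nabla u^\kappa$ are both of size $(\kappa t)^{-1/2}$, and the direct energy estimate for a perturbation loses a factor $\exp(C\sqrt{t/\kappa})$.

Throughout, $0<T<\infty$ and $h\in C^\infty([0,T]\times\T^{d-1})$ solves \eqref{muskat} with $h(0)=h_0$. No smallness or analyticity is assumed.

\begin{theorem}[Vanishing diffusion limit]\label{t1}
There is $T_*\in(0,T]$, depending only on $h$, with
\[
T_*=T\qquad\text{if }d=2,
\]
and there are $\kappa_0,c,C>0$ such that, for $0<\kappa\le\kappa_0$, $0<t\le T_*$ and $1\le q<\infty$,
\begin{gather}
c(\kappa t)^{\frac1{2q}}\le\|\rho^\kappa(t)-\rho^0(t)\|_{L^q}\le C(\kappa t)^{\frac1{2q}},\label{rate}\\
\|u^\kappa(t)-u^0(t)\|_{L^2}\le C(\kappa t)^{\frac14}.\label{urate}
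\end{gather}
\end{theorem}

To describe the layer, let $a(t,x)$ be the trace from above of the horizontal part of $u^0$, and set
\[
A=|N|^2,\qquad b=-\frac{\nabla h}{A},\qquad
\Phi(\zeta)=\frac1{\sqrt{4\pi}}\int_\zeta^\infty e^{-s^2/4}\,ds,
\]
\[
V=a+b\,\Phi(\zeta),\qquad
\gamma=\dv_xV+(\partial_t+V\cdot\nabla_x)\log\sqrt A .
\]
The variable $\zeta\in\R$ labels the level set $\{\rho=\Phi(\zeta)\}$. The unknown $w$ below is the factor by which the level sets are compressed, relative to pure diffusion.

\begin{theorem}[Regularity of the transition layer]\label{t2}
The equation
\begin{equation}\label{layer}
t(\partial_t+V\cdot\nabla_x)w
=w^2\Bigl(w_{\zeta\zeta}-\frac\zeta2w_\zeta\Bigr)+\frac{w-w^3}2+t\gamma w
\end{equation}
has a smooth solution on $(0,T_*]\times\T^{d-1}\times\R$, with $T_*=T$ if $d=2$, such that
\begin{equation}\label{wb}
e^{-Ct}\le w\le e^{Ct},\qquad
|\partial_x^\alpha\partial_\zeta^k(w-1)|\le C_{\alpha,k}\,t\,(1+|\zeta|)^{-k}
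\end{equation}
for all $\alpha$ and $k$.
\end{theorem}

\begin{theorem}[Complete expansion]\label{t3}
Set $\delta=\sqrt{\kappa t}$ and $z=(y-h(t,x))/\delta$. There are a function $f_0(t,x)$ and profiles $\varrho_j(t,x,z)$, independent of $\kappa$, with the following properties. The leading profile is defined by
\begin{equation}\label{inv}
\varrho_0(t,x,Z(t,x,\zeta))=\Phi(\zeta),\qquad
Z=f_0+\int_0^\zeta\frac{\sqrt A}{w}\,d\zeta' .
\end{equation}
For $j\ge1$, $\varrho_j$ has Gaussian decay in $z$. For all integers $n,m\ge0$, all sufficiently small $\kappa$, $0<t\le T_*$ and $1\le q\le\infty$,
\begin{equation}\label{exp}
\Bigl\|\rho^\kappa-\sum_{j=0}^n\delta^j\varrho_j\Bigr\|_{L^q}\le C_n\delta^{n+1+\frac1q},\qquad
\Bigl\|\rho^\kappa-\sum_{j=0}^n\delta^j\varrho_j\Bigr\|_{H^m}\le C_{n,m}\delta^{n+\frac32-m}.
\end{equation}
Moreover,
\begin{equation}\label{uexp}
\bigl\|u^\kappa-u^0-(\varrho_0-\rho^0)(A^{-1}N-e)\bigr\|_{L^\infty}\le C\delta .
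\end{equation}
\end{theorem}

\begin{remark}
For $d\ge3$, Theorems~\ref{t1} and~\ref{t3} hold up to any time for which \eqref{layer} has a solution satisfying \eqref{wb}. We do not prove that this is the whole Muskat lifespan. The unstable regime and unequal viscosities are not treated.
\end{remark}

\begin{table}[H]
\centering\small
\caption{Diffusive regularizations of interfaces.}
\begin{tabularx}{\linewidth}{@{}XXX@{}}
\toprule
Model & Setting & Conclusion\\
\midrule
Darcy (this work) & Stable smooth graph, any size & Limit, sharp rate, full expansion\\
Darcy \cite{MO} & Unstable front & Bounds on the mixing zone\\
Layer model \cite{vDP} & Self-similar flow & Existence of the profile\\
Navier--Stokes \cite{Sueur} & Vortex patch & Full expansion\\
\bottomrule
\end{tabularx}
\end{table}

Our starting point is the work of Luo and Wang \cite{LW} on the primitive equations without thermal diffusion. They describe a stratified state by the vertical inverse of its label, for which transport becomes a horizontal conservation law. They also weight perturbations by the reciprocal of the stratification, so that the principal coupling cancels. We apply both ideas to a stratification of size $\delta^{-1}$ inside the layer that decays like a Gaussian outside. The inverse map yields \eqref{layer}, which is a form of Crocco's transformation \cite{OS}. Division by the stratification removes the derivative loss for the correctors, as in the Prandtl theory of \cite{AWXY,MW}. Level-set coordinates for IPM also appear in \cite{CFG,BCSW}.

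Two further steps are needed. The first is the regularity of the layer. Hypoelliptic estimates give regularity for monotone Prandtl flows \cite{XZZ,JLY} and for a kinetic model problem \cite{IM}. Here the shear $b$ vanishes at every extremum of the interface, and these estimates degenerate. We show that the oscillation of $w$ still decays across scales. It follows that $w_{\zeta\zeta}-\frac\zeta2w_\zeta$ is integrable in time along every horizontal trajectory, which rules out blow-up.

The second step is a linear estimate with only polynomial loss in $\kappa$. We write a perturbation as $-\xi\cdot\nabla\rho$. In the equation for the displacement $\xi$, the singular shear and the singular buoyancy combine into the Hessian of the pressure, and stable stratification bounds this Hessian from below. The Lagrangian viewpoint is that of \cite{Otto}, and convexity of the pressure as a stability condition is familiar from \cite{Bre}. Diffusion does not preserve the constraint $\dv\xi=0$. We choose the tangential part of $\xi$ so that $\dv\xi$ obeys a good equation. As in \cite{ABC}, a high-order approximate solution then absorbs the polynomial loss.

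Section~\ref{s2} contains the potential theory and two linear lemmas. Section~\ref{s3} constructs the layer and proves Theorem~\ref{t2}. Section~\ref{s4} builds the approximate solutions, and Section~\ref{s5} proves their linear stability. Theorems~\ref{t1} and~\ref{t3} are proved in Section~\ref{s6}.

\section{Preliminaries}\label{s2}

\subsection{Notation and known estimates}

Write $\langle z\rangle=(1+z^2)^{1/2}$ and $\|\cdot\|=\|\cdot\|_{L^2(\Omega)}$. The following classes consist of smooth functions on $(0,T_*]\times\T^{d-1}\times\R$, with bounds uniform in $(t,x)$.
\begin{itemize}
\item $f\in S^k$ if $|\partial_x^\alpha\partial_z^jf|\le C_{\alpha,j}\langle z\rangle^{k-j}$ for all $\alpha,j$.
\item $f\in\cP$ if each $\partial_x^\alpha\partial_z^jf$ is bounded by some power of $\langle z\rangle$.
\item $f\in\cP_0$ if $f\in\cP$ and $f$ is independent of $z$.
\end{itemize}
We use the same notation with $\zeta$ in place of $z$.

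If $\rho_1,\rho_2$ are finite-energy solutions of the equations in \eqref{ipm}, bounded by $M$, their difference $r$ satisfies $\frac12\frac d{dt}\|r\|^2+\kappa\|\nabla r\|^2\le M\|r\|\|\nabla r\|$. Hence
\begin{equation}\label{crude}
\|r(t)\|\le e^{M^2(t-s)/\kappa}\|r(s)\|,\qquad t\ge s.
\end{equation}

Three published results will be used when $d=2$. Let
\[
\mathcal Q_r=(-r^2,0]\times(-r^3,r^3)\times(-r,r).
\]
Let $f(t,x,v)$ be smooth on $\mathcal Q_r$, and assume $M^{-1}\le\mathsf a\le M$ and $|\mathsf b|\le M$.
\begin{enumerate}
\item[(K1)] If $f_t+vf_x=(\mathsf af_v)_v+\mathsf bf_v+\mathsf s$, then
\[
\|f\|_{C^{\alpha_0}(\mathcal Q_{r/2})}\le C(\|f\|_{L^\infty(\mathcal Q_r)}+\|\mathsf s\|_{L^\infty(\mathcal Q_r)}),
\]
where $\alpha_0>0$ and $C$ depend only on $M,r$. See \cite{GIMV}.
\item[(K2)] If $f_t+vf_x=\mathsf af_{vv}+\mathsf bf_v+\mathsf s$ and the $C^{\alpha_0}$ norms of $\mathsf a,\mathsf b$ are at most $M$, then on $\mathcal Q_{r/2}$
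\[
|f_v|+|f_{vv}|\le C(\|f\|_{L^\infty(\mathcal Q_r)}+\|\mathsf s\|_{C^{\alpha_0}(\mathcal Q_r)}),
\]
with $C=C(M,r,\alpha_0)$. This is contained in the Schauder estimate of \cite{IM}.
\item[(A)] For $d=2$, the solution $h$ extends beyond $T$ and is real analytic in $(t,x)$ for $t>0$. See \cite[Theorem~1.1]{MM}.
\end{enumerate}

\subsection{The velocity of a thin layer}

Let $\Gamma$ be the fundamental solution of $\Delta$ on $\Omega$ whose horizontal mean is a multiple of $\max(-y,0)$ and whose other Fourier modes decay. For $\varphi\in C^\infty(\T^{d-1})$, define
\[
\mathcal S\varphi=\int\Gamma(x-x',y-h(t,x'))\varphi(x')\,dx',\qquad
\mathcal U\varphi=-\nabla\mathcal S\varphi-\varphi\one_{\{y<h\}}e .
\]
Then $\dv\mathcal U\varphi=0$ and $u^0=\mathcal U1$.

We recall the classical properties of the single-layer potential \cite[Chapter~7]{Tay}. On each closed side of the graph, $\nabla\mathcal S\varphi$ is smooth, and each of its derivatives is bounded by some $C^k$ norm of $\varphi$. The dependence on $t$ is smooth. The upper trace of $\nabla\mathcal S\varphi$ exceeds the lower trace by $\varphi N/A$. Therefore
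\begin{equation}\label{jump}
\mathcal U\varphi-\varphi\one_{\{y<h\}}(A^{-1}N-e)\quad\text{is Lipschitz on }\Omega .
\end{equation}
The traces $U^\pm\varphi$ of the horizontal part of $\mathcal U\varphi$, from above and below, satisfy $U^-\varphi=U^+\varphi+b\varphi$ and $U^+1=a$. The operators $U^\pm$ are classical pseudodifferential operators of order zero.

We will need the first-order operator
\[
\mathcal Mf:=\dv_x(af-U^+f).
\]
To compute its principal symbol, freeze $\nabla h$ and put
\[
D=(A|k|^2-(k\cdot\nabla h)^2)^{1/2}\ge|k|,\qquad \lambda=(ik\cdot\nabla h-D)/A .
\]
Above the plane, $\mathcal Se^{ik\cdot x}=-(2D)^{-1}e^{ik\cdot x+\lambda(y-h)}$. So $U^+$ has principal symbol $(ik-\lambda\nabla h)/(2D)$, and that of $\mathcal M$ has real part $D/(2A)\ge c|k|$.

A \emph{profile} is a function $\varrho(t,x,z)$ such that $m=-\varrho_z$ and all its $(x,z)$-derivatives decrease rapidly in $z$, uniformly in $(t,x)$, with $\varrho(+\infty)=0$ and $\varrho(-\infty)=\iota\in\{0,1\}$.

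\begin{lemma}\label{lvel}
Let $\varrho$ be a profile and let $0<\delta\le1$ be a parameter. Let $u,p$ be the Darcy velocity and pressure of $\rho=\varrho(t,x,(y-h)/\delta)$, and let $u'$ be the horizontal part of $u$. At $y=h+\delta z$, for every $n$,
\[
(u',N\cdot u)=\sum_{k<n}\delta^k(U_k[\varrho],W_k[\varrho])+\delta^n\mathcal R_n .
\]
Here $U_k,W_k\in\cP$ are independent of $\delta$, and $\mathcal R_n$ is bounded in $\cP$ uniformly in $\delta$. The first coefficients are
\begin{gather}
U_0=\iota a+b\varrho,\qquad W_0=\iota h_t,\notag\\
W_1=-\iota z\dv_xa+\dv_x\Bigl(U^+\!\int_\R z'm\,dz'+b\int_z^\infty\varrho\,dz'\Bigr).\label{W1}
\end{gather}
Uniformly on $\Omega$,
\begin{equation}\label{hess}
u=\iota u^0+(\rho-\iota\rho^0)(A^{-1}N-e)+O(\delta),\qquad
\nabla^2p=-\partial_y\rho\,\frac{N\otimes N}{A}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Since $\varrho(z)=\int m(z')\one_{\{z<z'\}}dz'$, vertical translation invariance gives
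\begin{equation}\label{sup}
(u,p)(x,y)=\int_\R(\mathcal U,\mathcal S)[m(\cdot,z')](x,y-\delta z')\,dz' .
\end{equation}
This velocity decays at both ends because $\int m\,dz'=\iota$ is independent of $x$. Put $y=h+\delta z$ and $z'=z-\sigma$. Expand $\mathcal U[m(\cdot,z-\sigma)](x,h+\delta\sigma)$ by Taylor's formula in its last argument, separately for $\sigma>0$ and $\sigma<0$. Derivatives in $z$ fall only on $m$, so the coefficients and the remainder have the stated bounds.

The formulas for $U_0,W_0$ follow from \eqref{jump} and \eqref{muskat}. By incompressibility, the traces of $\partial_y(N\cdot\mathcal U\varphi)$ are $-\dv_xU^\pm\varphi$. Hence
\[
W_1=-\dv_x\int_\R(z-z')\bigl(U^++b\one_{\{z<z'\}}\bigr)m(\cdot,z')\,dz',
\]
which is \eqref{W1}. The first part of \eqref{hess} follows from \eqref{jump} and \eqref{sup}. Finally, $\nabla^2\mathcal S\varphi$ is a bounded function plus $\varphi N\otimes N/A$ times the Dirac mass in $y-h$. Inserting this in \eqref{sup} gives the second part.
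\end{proof}

\subsection{Two linear problems singular at the initial time}

\begin{lemma}\label{lshift}
For a constant $\nu>0$ and $F\in\cP_0$, the equation $t(f_t+\mathcal Mf)+\nu f=F$ has a solution $f\in\cP_0$.
\end{lemma}

\begin{proof}
By G\aa rding's inequality, $\partial_t+\mathcal M$ has an evolution operator $\mathcal E(t,s)$ that is bounded on every $H^m(\T^{d-1})$, uniformly for $0\le s\le t\le T$. Take $f(t)=t^{-\nu}\int_0^ts^{\nu-1}\mathcal E(t,s)F(s)\,ds$.
\end{proof}

\begin{lemma}\label{lfuchs}
Let $\mathsf V\in S^0$, with $\mathsf V_z$ rapidly decreasing in $z$. Let $\beta,\nu,F\in\cP$ satisfy $\beta_z\ge-Ct$ and $\nu\ge1-Ct$. Then
\[
t\theta_t+t\mathsf V\cdot\nabla_x\theta+\beta\theta_z-A\theta_{zz}+\nu\theta=F
\]
has a solution $\theta\in\cP$.
\end{lemma}

\begin{proof}
The change of variable $z\mapsto z/\sqrt A$ preserves the hypotheses and reduces the problem to $A=1$. Replace the argument $z$ of $\beta,\nu,F$ by $n\tanh(z/n)$. The hypotheses then hold uniformly in $n$, and the coefficients are bounded with all their spatial derivatives. With zero data at $t=1/n$, this degenerate parabolic problem has a solution with bounded spatial derivatives \cite{OR}. By compactness, it suffices to prove polynomial bounds independent of $n$.

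Assume such bounds for derivatives of order less than $m$. For $|\alpha|=i\le m$, put $\theta_\alpha=\partial_x^\alpha\partial_z^{m-i}\theta$. Let $M_i=\max_{|\alpha|=i}|\theta_\alpha|$, with $M_{-1}=M_{m+1}=0$. Let $\cL_i$ be the operator of the equation with $\nu$ replaced by $\nu+(m-i)\beta_z$. For some $p,q\ge1$, differentiation gives
\[
|\cL_i\theta_\alpha|\le C\langle z\rangle^pM_{i-1}+CtM_i+Ct\langle z\rangle^{-p}M_{i+1}+C\langle z\rangle^q .
\]
The first three terms come from $\nabla_x\beta$, $\nabla_x\mathsf V$ and $\mathsf V_z$, respectively.

Set $\psi_i=Ke^{Kt}\lambda^i(R^2+z^2)^{(q+pi)/2}$. Since $z\beta\ge-Ctz^2-C|z|$, for large $R$ we have
\[
\cL_i\psi_i\ge(\tfrac34+(K-C)t)\psi_i .
\]
Wherever $M_j\le\psi_j$ for all $j$, we also have
\[
|\cL_i\theta_\alpha|\le C(\lambda^{-1}+t+t\lambda R^p+K^{-1})\psi_i .
\]
Choose $\lambda$, and then $K$, so large that the second bound is strictly smaller than the first. Since $\psi_i\to\infty$ as $|z|\to\infty$, any contact between $\pm\theta_\alpha$ and $\psi_{|\alpha|}$ occurs first at a finite point. At that point $\cL_i(\psi_i\mp\theta_\alpha)\le0$, a contradiction. Thus $M_i\le\psi_i$.
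\end{proof}

\section{The transition layer}\label{s3}

\subsection{The inverse map}

Let $\rho=\varrho(t,x,z;\delta)$, with $\delta=\sqrt{\kappa t}$ and $z=(y-h)/\delta$. Then $t(\partial_t+u\cdot\nabla-\kappa\Delta)\rho$ equals
\begin{equation}\label{inner}
t\varrho_t+\frac\delta2\varrho_\delta-\frac z2\varrho_z+tu'\cdot\nabla_x\varrho
+t\frac{N\cdot u-h_t}{\delta}\varrho_z-(\delta\nabla_x-\nabla h\,\partial_z)^2\varrho-\varrho_{zz}.
\end{equation}
By Lemma~\ref{lvel}, the equation at order $\delta^0$ is $\mathcal K\varrho_0=0$, where
\[
\mathcal K=t\partial_t+tV\cdot\nabla_x+\Bigl(t\omega-\frac z2\Bigr)\partial_z-A\partial_z^2,\qquad
V=a+b\varrho_0,\quad\omega=W_1[\varrho_0].
\]
By \eqref{W1}, $\omega_z=-\dv_xV$, with the divergence taken at fixed $z$.

\begin{lemma}\label{linv}
Suppose that $w$ satisfies \eqref{layer} and \eqref{wb}. There is $f_0\in\cP_0$ such that \eqref{inv} defines a profile with $\mathcal K\varrho_0=0$. Its stratification $\mu=-\partial_z\varrho_0$ satisfies
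\begin{equation}\label{mu}
\begin{gathered}
0<\mu\le Ce^{-cz^2},\qquad\log\mu\in S^2,\qquad P:=\mu^{-1}\nabla_x\varrho_0\in S^1,\\
A\,\partial_z^2\log\mu=-\tfrac12+O(t).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Put $J=Z_\zeta=\sqrt A/w$. For any $f_0\in\cP_0$, both $Z$ and its inverse $\zeta(t,x,z)$ lie in $S^1$, and $\langle\zeta\rangle$ is comparable to $\langle z\rangle$. We have
\[
\mu=-\frac{\Phi'(\zeta)}J,\qquad P=\nabla_xZ,\qquad
A\,\partial_z^2\log\mu=w\Bigl(w_{\zeta\zeta}-\frac\zeta2w_\zeta\Bigr)-\frac{w^2}2 .
\]
This proves \eqref{mu}.

Since $\Phi''=-\frac\zeta2\Phi'$, the chain rule gives $\mathcal K\varrho_0=\mu Y$, where
\[
Y=t\bigl(Z_t+V\cdot\nabla_xZ-\omega(t,x,Z)\bigr)+\frac Z2-A\Bigl(\frac{J_\zeta}{J^2}+\frac\zeta{2J}\Bigr).
\]
The divergence of $V$ at fixed $z$ equals its divergence at fixed $\zeta$ minus $V_\zeta\cdot\nabla_xZ/J$. Hence, in the variables $(t,x,\zeta)$,
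\[
Y_\zeta=t\bigl(J_t+\dv_x(VJ)\bigr)+\frac J2-A\,\partial_\zeta\Bigl(\frac{J_\zeta}{J^2}+\frac\zeta{2J}\Bigr).
\]
On substituting $J=\sqrt A/w$, the equation $Y_\zeta=0$ becomes \eqref{layer}. So $Y$ is independent of $\zeta$.

Let $Y^0,\omega^0$ correspond to $f_0=0$. Evaluation at $\zeta=0$ shows that $Y^0\in\cP_0$. By \eqref{W1},
\[
\omega(z)=\omega^0(z-f_0)-f_0\dv_xa+\dv_xU^+f_0+\varrho_0\,b\cdot\nabla f_0 .
\]
Therefore $Y=t(\partial_tf_0+\mathcal Mf_0)+\frac12f_0+Y^0$. Lemma~\ref{lshift} provides $f_0$ with $Y=0$.
\end{proof}

\subsection{Local existence and behaviour at infinity}

Write
\[
\mathcal O=\partial_\zeta^2-\frac\zeta2\partial_\zeta,\quad\Theta=\mathcal Ow,\quad
\cL=t(\partial_t+V\cdot\nabla_x)-w^2\mathcal O,\quad H(w)=\frac{w-w^3}2 .
\]
Then \eqref{layer} reads $\cL w=H(w)+t\gamma w$. For $R\ge1$, put $\zeta=R\sinh s$ and $\varpi=R\cosh s$. In this variable,
\[
\mathcal O=\varpi^{-2}\partial_s^2-(\tfrac12+\varpi^{-2})\tanh s\,\partial_s .
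\]
For every $R$, the class $S^0$ consists of the functions with bounded $(x,s)$-derivatives of all orders. It contains $V$ and $\gamma$. Set
\[
D=(\nabla_x,\partial_s),\qquad E_m=|D^mw|^2,\qquad n_m(t)=\sum_{1\le k\le m}\|D^kw(t)\|_\infty,\qquad n_0=0 .
\]

\begin{lemma}\label{lloc}
There is $T_0>0$ such that \eqref{layer} has a solution satisfying \eqref{wb} on $(0,T_0]$. It continues in $(0,T]$, with \eqref{wb}, as long as $n_2$ is bounded. For $m\ge1$,
\begin{equation}\label{bern}
\cL E_m\le\Bigl[-\frac32+\frac{c_m}{R^2}+C_m(t+|\Theta|+n_{m-1})\Bigr]E_m+C_m(t+n_{m-1})^2 .
\end{equation}
Here $c_m$ depends only on $m,h$, while $C_m$ depends also on $R$ and on an upper bound for $n_{m-1}$. There are smooth functions $w_\pm$ on $[0,T]\times\T^{d-1}$ such that, on the whole interval of existence,
\begin{equation}\label{tail}
|w-w_\pm|\le C(h)\,t\langle\zeta\rangle^{-2}\qquad\text{for }\pm\zeta\ge-1 .
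\end{equation}
\end{lemma}

\begin{proof}
We first solve from time $\epsilon>0$ with $w(\epsilon)=1$. Comparison with $e^{\pm t\|\gamma\|_\infty}$ gives the first bound in \eqref{wb}. In particular, $2H'(w)=-2+O(t)$.

Let $D^\alpha$ be a derivative of order $m$ containing $\alpha_s$ derivatives in $s$. Every derivative of $\varpi^{-2}$ is $O(\varpi^{-2})$, so Leibniz's rule gives
\[
\cL D^\alpha w=\Bigl(H'(w)-\frac{\alpha_sw^2}{2\cosh^2s}\Bigr)D^\alpha w+\mathcal R_\alpha,
\]
where
\begin{align*}
|\mathcal R_\alpha|\le{}&(c_m+C_mn_{m-1})\varpi^{-2}(|\partial_sD^mw|+|D^mw|)\\
&+C_m(t+|\Theta|+n_{m-1})|D^mw|+C_m(t+n_{m-1}).
\end{align*}
The factor $\Theta$ arises when all derivatives fall on $w^2$. Since
\[
\cL E_m=2D^mw\cdot\cL D^mw-2w^2\varpi^{-2}|\partial_sD^mw|^2,
\]
Young's inequality proves \eqref{bern}.

The same computation applies if $\epsilon't\Delta_{x,s}w$ is added to the right side of \eqref{layer}, which makes the problem uniformly parabolic. For $m=1,2$, the maximum principle applied to \eqref{bern} bounds $n_2$ on a time interval determined by its starting value. For $m\ge3$, the inequality is linear once $n_{m-1}$ is bounded. Letting $\epsilon'\to0$ gives local existence from any positive time, together with the continuation criterion.

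Next fix $R$ with $c_1,c_2\le R^2/2$. As long as $|\Theta|$ is below a small fixed constant, \eqref{bern} gives $\cL E_1\le CtE_1+Ct^2$, so $E_1\le Ct^2$. It then gives $E_2\le Ct^2$ in the same way. Thus $|\Theta|\le Ct$, and the bootstrap closes on $[\epsilon,T_0]$ with $T_0$ independent of $\epsilon$. For $m\ge3$, choose $R^2\ge2c_m$ and argue by induction to obtain $E_m\le C_mt^2$. A subsequence as $\epsilon\to0$ gives the required solution.

Finally, let $V_\pm,\gamma_\pm$ be the limits of $V,\gamma$ as $\zeta\to\pm\infty$. Solve
\[
(\partial_t+V_\pm\cdot\nabla_x)q_\pm+2\gamma_\pm q_\pm=1,\qquad q_\pm(0)=0 .
\]
Then $w_\pm=(t/q_\pm)^{1/2}=1+O(t)$ are smooth and solve the limiting forms of \eqref{layer}. The difference $\tilde w=w-(1-\Phi)w_+-\Phi w_-$ therefore satisfies
\[
|(\cL+\nu)\tilde w|\le Ct\langle\zeta\rangle^{-2},\qquad \nu=1+O(t),\qquad \tilde w=O(t).
\]
These constants use only the first bound in \eqref{wb}. For $R=4$ we have $\mathcal O\varpi^{-2}\le\frac{11}8\varpi^{-2}$. Hence $\psi=e^{Kt}(Kt\varpi^{-2}+\epsilon)$ satisfies $(\cL+\nu)\psi\ge\frac12\psi$ for large $K$. Comparison and $\epsilon\to0$ prove \eqref{tail}.
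\end{proof}

\subsection{Proof of Theorem~\ref{t2}}

For $d\ge3$, Lemma~\ref{lloc} is the assertion. Let $d=2$, and suppose that $w$ exists on $(0,T_1)$ with $T_0<T_1\le T$. We will bound $n_2$ on $[T_0,T_1)$.

By (A), $b$ is analytic for $t>0$. So is $a$, because
\[
a+\frac b2=-\frac1{4\pi}\,\mathrm{p.v.}\!\int_{-\pi}^\pi
\frac{\sin\sigma\,d\sigma}{\cosh(h(t,x)-h(t,x-\sigma))-\cos\sigma}
\]
and the even part of the integrand in $\sigma$ is analytic in $(t,x,\sigma)$. Change the variable $x$ by the flow of $a$ on $[T_0/2,T]$. The transport operator becomes
\[
\partial_t+\Phi(\zeta)B(t,x)\partial_x,
\]
where $B$ is analytic near $[T_0/2,T]\times\T$ and is a positive multiple of $b$. If $B\equiv0$, then $h$ is constant and $w\equiv1$. Otherwise the set $\mathcal Z=\{x:B(\cdot,x)\equiv0\}$ is finite.

\begin{lemma}\label{lpoly}
There is an integer $k_0$ with the following property. Let $x\in\T$, let $I\subset[T_0/2,T]$ be a sufficiently short interval, and put $\beta=\max_I|B(\cdot,x)|$. Then
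\[
|I|^m\max_I|\partial_t^mB(\cdot,x)|\le C_m\beta\quad(m\ge0),\qquad
\max_I|B(\cdot,x)-\Pi|\le C|I|\beta
\]
for some polynomial $\Pi$ of degree less than $k_0$. The constants and the bound on $|I|$ are uniform.
\end{lemma}

\begin{proof}
Near a point $(t_*,x_*)$, write $B=(x-x_*)^j\tilde B$ with $\tilde B(\cdot,x_*)\not\equiv0$. Some time derivative of $\tilde B$ is nonzero at that point. By compactness there is $k_0$ such that $|\partial_t^mB|\le C_m\sum_{k<k_0}|\partial_t^kB|$ everywhere, for all $m$.

Put $M=\max_{k<k_0}|I|^k\max_I|\partial_t^kB|$. Let $\Pi$ be the Taylor polynomial of degree $k_0-1$ at an endpoint of $I$. Then $|I|^k|\partial_t^k(B-\Pi)|\le C|I|M$ for $k<k_0$. Equivalence of norms on polynomials gives $M\le C\beta+C|I|M$. Hence $M\le C\beta$, and both claims follow.
\end{proof}

\begin{proposition}\label{ptheta}
There is $\alpha\in(0,1)$ such that for every $\lambda>0$ there are $\tau_\lambda,C_\lambda>0$ with the following property. If $T_0\le t_0<T_1$, $x_0\notin\mathcal Z$, $\tau\le\tau_\lambda$ and
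\begin{equation}\label{good}
\min_{[t_0-\tau,t_0]}|B(\cdot,x_0)|\ge\lambda\max_{[t_0-\tau,t_0]}|B(\cdot,x_0)|,
\end{equation}
then $\sup_\zeta|\Theta(t_0,x_0,\zeta)|\le C_\lambda\tau^{\alpha-1}$.
\end{proposition}

\begin{proof}
\emph{Rescaling.} Fix $\zeta_0$, and let $0<r\le r_1:=r_0/\langle\zeta_0\rangle$, where $r_0$ is a small constant. Set
\[
\beta_r=\max_{[t_0-r^2,t_0]}|B(\cdot,x_0)|>0,\qquad\ell_r=r^3\beta_r|\Phi'(\zeta_0)| .
\]
Let $\dot X=\Phi(\zeta_0)B(t,X)$ with $X(t_0)=x_0$. Introduce
\[
t=t_0+r^2\hat t,\qquad x=X(t)+\ell_r\hat x,\qquad\zeta=\zeta_0+r\hat\zeta .
\]
Let $Q_r$ be the image of $\hat Q=[-1,0]\times[-1,1]^2$, and put $o_r=\osc_{Q_r}w+r^2$. In the new variables, $f=w$ satisfies
\begin{equation}\label{resc}
f_{\hat t}+\hat Bf_{\hat x}=t^{-1}f^2\Bigl(f_{\hat\zeta\hat\zeta}-\frac{r\zeta}2f_{\hat\zeta}\Bigr)+r^2\bigl(t^{-1}H(f)+\gamma f\bigr),
\end{equation}
where
\[
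\hat B=\frac{\Phi(\zeta)-\Phi(\zeta_0)}{r|\Phi'(\zeta_0)|}\,\frac{B(t,x)}{\beta_r}
+r^2\Phi(\zeta_0)\,\hat x\int_0^1B_x(t,X+\sigma\ell_r\hat x)\,d\sigma .
\]
The first quotient has $\hat\zeta$-derivative $-\exp(-r\zeta_0\hat\zeta/2-r^2\hat\zeta^2/4)$. By Lemma~\ref{lpoly}, $B(t,x_0)/\beta_r$ is bounded in every $C^k(\hat Q)$. The equation for $X$ gives the same bounds for $(X-x_0)/(r^2\beta_r)$. Hence $(B(t,x)-B(t,x_0))/\beta_r=O(r^2)$ in every $C^k(\hat Q)$. Thus, uniformly in all parameters,
\begin{equation}\label{Bhat}
\|\hat B\|_{C^k(\hat Q)}\le C_k,\qquad\hat B(\hat t,0,0)=0,\qquad
|\hat B_{\hat\zeta}|\ge c\Bigl(\frac{|B(t,x_0)|}{\beta_r}-Cr^2\Bigr).
\end{equation}

\emph{Nondegenerate windows.} Suppose that $|\hat B_{\hat\zeta}|\ge\eta$ on $[\hat t_*-\eta,\hat t_*]\times[-1,1]^2\subset\hat Q$. Use $v=\hat B$ as a variable in place of $\hat\zeta$. On a backward cylinder at $(\hat t_*,0,0)$, of size depending only on $\eta$, equation \eqref{resc} becomes
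\[
f_{\hat t}+vf_{\hat x}=a_1f^2f_{vv}+(a_2f^2+a_3)f_v+r^2\bigl(t^{-1}H(f)+\gamma f\bigr).
\]
The $a_i$ have bounded $C^1$ norms, and $a_1\ge c_\eta$. Since $-f_{vv}=(f^2(1/f)_v)_v$, the function $1/f$ solves an equation of the form (K1) with source $O(r^2)$. Subtract a constant and apply (K1) to $1/f$. The coefficients of the equation for $f$ are then H\"older continuous, so (K2) applies to $f$ minus a constant. In a smaller backward cylinder we obtain
\begin{equation}\label{window}
[f]_{C^{\alpha_\eta}}+|f_{\hat\zeta}|+|f_{\hat\zeta\hat\zeta}|\le C_\eta\,o_r .
\end{equation}

\emph{Decay of the oscillation.} This step does not use \eqref{good}. By Lemma~\ref{lpoly}, $|B(t,x_0)|\ge\beta_r/2$ on a $\hat t$-interval of fixed length. If $r_0$ is small, \eqref{Bhat} therefore provides a nondegenerate window with a fixed $\eta$ and with $\hat t_*\le-\eta$.

Write $O=\osc_{Q_r}w$, and assume $O\ge r^2$. One of $f-\min_{\hat Q}f$ and $\max_{\hat Q}f-f$, which we call $g$, is at least $O/2$ at $(\hat t_*,0,0)$. By \eqref{window}, $g\ge O/4$ at time $\hat t_*$ for $|\hat x|,|\hat\zeta|\le c_1$.

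By \eqref{Bhat}, $|\hat B|\le C_1(|\hat x|+|\hat\zeta|)$. Put $c_2=\frac12c_1e^{-C_1}$ and consider the region
\[
\hat t_*\le\hat t\le0,\qquad|\hat\zeta|\le c_2,\qquad|\hat x|+c_2\le c_1e^{-C_1(\hat t-\hat t_*)} .
\]
No characteristic of $\partial_{\hat t}+\hat B\partial_{\hat x}$ enters through the $\hat x$-sides, so the maximum principle needs no data there. Regard \eqref{resc} as a linear equation with source $O(r^2)$. For large $K$, the function $e^{-K(\hat t-\hat t_*)}(1-\hat\zeta^2/c_2^2)^2$ is a subsolution of the homogeneous equation. Comparison gives $g\ge cO-Cr^2$ for $\hat t\ge-\eta$, $|\hat x|\le c_2$ and $|\hat\zeta|\le c_2/2$.

Since $\ell_{\vartheta r}\le\vartheta^3\ell_r$, this set contains $Q_{\vartheta r}$ for a fixed small $\vartheta$. Thus
\[
o_{\vartheta r}\le(1-c)o_r+Cr^2 .
\]
This inequality is also true when $O<r^2$. The projection of $Q_{r_1}$ to $(t,x)$ has diameter $O(r_1^2)$, so \eqref{tail} gives $o_{r_1}\le Cr_1^2$. Iteration yields a fixed $\alpha\in(0,1)$ with
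\begin{equation}\label{decay}
o_r\le Cr^{2\alpha}r_1^{2-2\alpha}\qquad(0<r\le r_1).
\end{equation}

\emph{Conclusion.} Assume \eqref{good} and take $r=\min(\sqrt\tau,r_1)$. If $\tau_\lambda$ is small, \eqref{Bhat} gives a nondegenerate window with $\hat t_*=0$ and $\eta=\eta(\lambda)$. By \eqref{window} and \eqref{decay},
\[
|\Theta(t_0,x_0,\zeta_0)|\le C_\lambda r^{-2}o_r\le C_\lambda(r_1/r)^{2-2\alpha}\le C_\lambda\tau^{\alpha-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $t_1<T_1$. Let $x(t)$ be a Lipschitz curve on $[T_0,t_1]$ with $|\dot x|\le|B(t,x)|$ and $x(t_1)\notin\mathcal Z$. By Gronwall's inequality, the curve never meets $\mathcal Z$. We claim that
\begin{equation}\label{kato}
\int_{T_0}^{t_1}\sup_\zeta|\Theta(t,x(t),\zeta)|\,dt\le C,
\end{equation}
with $C$ independent of $t_1$ and of the curve.

Let $\mathcal I(\tau)$ be the supremum of this integral over subintervals $I$ of length $\tau$. Given such an $I$, let $I^*$ be the interval of length $2\tau$ with the same right endpoint. Let $x_0$ be the value of the curve at that endpoint, and take $\beta,\Pi$ from Lemma~\ref{lpoly} for $(I^*,x_0)$. Since $|x(t)-x_0|\le C\tau\beta$ on $I$,
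\[
|B(t',x(t))-\Pi(t')|\le C\tau\beta\qquad(t\in I,\ t'\in I^*).
\]
Cut $I$ into $K$ equal pieces. At most $6k_0$ of them lie within $2\tau/K$ of the real part of a root of $\Pi$. If $t$ is in any other piece and $t'\in[t-\tau/K,t]$, then $t'$ is at distance at least $\tau/K$ from every root. Factoring $\Pi$ gives
\[
|\Pi(t')|\ge(1+2K)^{-k_0}\max_{I^*}|\Pi| .
\]
So for $\tau\le\tau(K)$, condition \eqref{good} holds at $(t,x(t))$ with length $\tau/K$ and with $\lambda$ depending only on $K$. Proposition~\ref{ptheta} yields
\[
\mathcal I(\tau)\le C_K\tau^\alpha+6k_0\,\mathcal I(\tau/K).
\]
Since $\alpha$ is independent of $K$, we may choose $K$ with $6k_0K^{-\alpha}\le\frac12$. The quantity $\sup_{\tau\le\tau(K)}\tau^{-\alpha}\mathcal I(\tau)$ is finite because $t_1<T_1$. It is therefore at most $2C_K$, which proves \eqref{kato}.

By \eqref{bern} with $m=1$, we have $t^{-1}\cL(1+E_1)\le C(1+|\Theta|)(1+E_1)$ on $[T_0,t_1]$. Consider the backward diffusion associated with $t^{-1}\cL$. Its noise acts only in $\zeta$, and its $x$-component satisfies $|\dot x|\le|B(t,x)|$. So \eqref{kato} holds along every sample path. The Feynman--Kac formula gives
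\[
1+E_1(t_1,x,\zeta)\le C\sup(1+E_1(T_0))
\]
for $x\notin\mathcal Z$, and by continuity for all $x$. With $n_1$ bounded, the same argument applies to \eqref{bern} with $m=2$. Thus $n_2$ is bounded on $[T_0,T_1)$, and Lemma~\ref{lloc} extends the solution to $(0,T]$.
\end{proof}

\section{Approximate solutions}\label{s4}

From now on $d\ge2$, $0<t\le T_*$, and $\kappa\le\min(1,1/T)$. By \eqref{mu}, the class $\mu\cP$ is closed under $(x,z)$-differentiation and under multiplication by $\cP$. It contains the $(x,z)$-derivatives of $\varrho_0$, and its elements are profiles with $\iota=0$.

\begin{proposition}\label{papp}
There are $\varrho_j\in\mu\cP$, $j\ge1$, such that for every $n$ the density $\rho^a=\sum_{j=0}^n\delta^j\varrho_j$ and its exact Darcy velocity $u^a$ satisfy
\begin{equation}\label{res}
\mathcal R:=(\partial_t+u^a\cdot\nabla-\kappa\Delta)\rho^a=t^{-1}\delta^{n+1}\mu\tilde{\mathcal R},
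\end{equation}
with $\tilde{\mathcal R}$ bounded in $\cP$ uniformly in $\kappa$.
\end{proposition}

\begin{proof}
Insert the sum into \eqref{inner} and use Lemma~\ref{lvel}. The terms of orders $\delta^{-1}$ and $\delta^0$ vanish. At order $\delta^j$ we must solve
\begin{equation}\label{corr}
\mathcal K\varrho_j+\frac j2\varrho_j+t\varrho_j\,b\cdot\nabla_x\varrho_0-t\mu W_1[\varrho_j]=\mu F_j .
\end{equation}
The right side is a sum of $(x,z)$-derivatives of earlier profiles with coefficients in $\cP$. Hence $F_j\in\cP$.

Differentiating $\mathcal K\varrho_0=0$ in $z$ gives
\[
\mathcal K\mu+t\mu\,b\cdot\nabla_x\varrho_0=(\tfrac12+t\dv_xV)\mu .
\]
So with $\varrho_j=\mu f$, equation \eqref{corr} becomes $\mathcal E_jf=F_j$, where
\begin{align*}
\mathcal E_jf={}&tf_t+t\dv_x(Vf)+\beta f_z-Af_{zz}+\frac{j+1}2f\\
&-t\dv_x\Bigl(U^+\!\int_\R\mu f\,dz'+b\int_z^\infty\mu f\,dz'\Bigr)
\end{align*}
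and $\beta=t\omega-\frac z2-2A\mu_z/\mu$. Differentiate in $z$. Since $V_z=-b\mu$, the two terms $t\dv_x(b\mu f)$ cancel, and $\theta=f_z$ must solve the local equation
\[
t\theta_t+t\dv_x(V\theta)+(\beta\theta)_z-A\theta_{zz}+\frac{j+1}2\theta=\partial_zF_j .
\]
By \eqref{mu}, $\beta_z=\frac12+O(t)$. Lemma~\ref{lfuchs} therefore gives a solution $\theta\in\cP$, and $F_j-\mathcal E_j\int_0^z\theta$ belongs to $\cP_0$.

On functions independent of $z$, we have $\mathcal E_j=t(\partial_t+\mathcal M)+\frac{j+1}2$. Lemma~\ref{lshift} thus provides $f_j\in\cP_0$ such that $f=f_j+\int_0^z\theta$ solves $\mathcal E_jf=F_j$. The remaining terms of \eqref{inner} have the form \eqref{res} by Lemma~\ref{lvel}.
\end{proof}

\section{Linear stability}\label{s5}

Fix $n\ge1$, and write
\[
\mathcal D=\partial_t+u^a\cdot\nabla-\kappa\Delta,\qquad G=-\nabla\rho^a,\qquad g=G\cdot e,\qquad L=\log\frac1\delta .
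\]
In this section $\kappa\le\kappa_n$ is small. The constant $C_0$ and the constants in $O(\cdot)$ are independent of $n$.

\begin{proposition}\label{plin}
There is $K$, independent of $n$, such that for $\kappa\le\kappa_n$ every solution of
\begin{equation}\label{lin}
\mathcal Dr=v\cdot G,\qquad v=-\mathbb P(re),
\end{equation}
satisfies $\|r(t)\|\le\delta(s)^{-K}\|r(s)\|$ for $0<s\le t\le T_*$.
\end{proposition}

\begin{proof}
By density, we may assume that $r(s)$ lies in every $H^m$.

\emph{Geometry of the layer.} By Proposition~\ref{papp}, $g=\delta^{-1}\mu(1+\delta Q)$ with $Q$ bounded in $\cP$. On $|z|\le4L$, the derivatives of $Q$ are bounded by powers of $L$. So for small $\kappa_n$ we have $g>0$ there, and
\[
G=g\tilde N,\qquad\tilde N=N-\delta(P,0)+\delta^2Q',\qquad\tilde N\cdot e=1,
\]
where the $(x,z)$-derivatives of $Q'$ are also bounded by powers of $L$. Recall that $\nabla=(\nabla_x,0)+\delta^{-1}N\partial_z$ and $P\in S^1$. Hence
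\begin{equation}\label{Nt}
|\tilde N-N|\le C_0\delta L,\qquad|\nabla\tilde N|\le C_0\qquad(|z|\le4L).
\end{equation}
By Gaussian decay,
\begin{equation}\label{out}
|G|+|\nabla G|\le\delta^{10}\qquad(|z|\ge L).
\end{equation}
In particular $g\ge-1$ everywhere. By \eqref{hess}, the pressure is therefore uniformly semiconvex:
\begin{equation}\label{semi}
\nabla^2p^a\ge-C_0\,\mathrm{Id}.
\end{equation}

Let $\chi\in C_c^\infty(-2,2)$ equal one on $[-1,1]$. Put
\[
\Lambda=\chi\Bigl(\frac z{2L}\Bigr)\nabla\log g=\delta^{-1}\ell N+\Lambda',
\]
where $\ell=\chi\,\partial_z\log g$ and $\Lambda'=\chi\,(\nabla_x\log g,0)$. Since $\log\mu\in S^2$,
\[
|\ell_z|\le C_0,\qquad|\ell|+|\nabla_x\ell|+|\partial_z\Lambda'|\le C_0L,\qquad|\Lambda'|+|\nabla_x\Lambda'|\le C_0L^2 .
\]
Consequently
\begin{equation}\label{Lam}
\nabla\Lambda=\delta^{-2}\ell_z\,N\otimes N+O(L/\delta),\qquad\kappa|\nabla\Lambda|\le C_0/t .
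\end{equation}

\emph{The displacement.} For a vector field $\xi$, define
\begin{align*}
\mathcal C\xi&=\xi\dv\Lambda-\xi\cdot\nabla\Lambda,\\
\sigma&=2\chi(z/L)\Bigl(\sum_j\partial_j\xi\cdot\partial_j\tilde N-\mathcal C\xi\cdot\tilde N\Bigr),\\
\mathcal B\xi&=2\Lambda\cdot\nabla\xi+2\mathcal C\xi+\sigma e .
\end{align*}
The leading part of $\mathcal C\xi$ is $\delta^{-2}\ell_z(A\xi-(\xi\cdot N)N)$, which is orthogonal to $N$. So \eqref{Nt} and \eqref{Lam} give
\begin{equation}\label{sig}
|\sigma|\le C_0\bigl(|\nabla\xi|+L\delta^{-1}|\xi|\bigr).
\end{equation}
Direct computation gives two identities:
\begin{equation}\label{ids}
\mathcal B\xi\cdot G=2\sum_j\partial_j\xi\cdot\partial_jG\quad\text{on }|z|\le L,\qquad
\dv\mathcal B\xi=\dv(2\Lambda\dv\xi+\sigma e).
\end{equation}
The term $\mathcal C\xi$ was included to obtain the second one.

With $v$ as in \eqref{lin}, let $\xi$ solve the linear parabolic system
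\begin{equation}\label{xi}
\mathcal D\xi-\xi\cdot\nabla u^a=v+\kappa\mathcal B\xi,\qquad\xi(s)=0 .
\end{equation}
Its coefficients are smooth and bounded on $[s,T_*]$, so $\xi$ lies in every $H^m$. Set
\[
r^\flat=r-\xi\cdot G,\qquad\vartheta=\dv\xi .
\]

\emph{The remainder.} Differentiating \eqref{res} gives $\mathcal DG_i=-\partial_iu^a\cdot G-\partial_i\mathcal R$. Together with \eqref{lin} and \eqref{xi}, this yields
\[
\mathcal Dr^\flat=\kappa\Bigl(2\sum_j\partial_j\xi\cdot\partial_jG-\mathcal B\xi\cdot G\Bigr)+\xi\cdot\nabla\mathcal R .
\]
By \eqref{ids}, \eqref{out} and \eqref{res}, the right side is bounded by $\kappa|\nabla\xi|+t^{-1}|\xi|$. Hence
\begin{equation}\label{e1}
\frac d{dt}\|r^\flat\|^2\le\frac\kappa4\|\nabla\xi\|^2+\frac{C_0}t\bigl(\|\xi\|^2+\|r^\flat\|^2\bigr).
\end{equation}

\emph{The divergence.} Since $u^a$ and $v$ are divergence free, \eqref{ids} gives $\mathcal D\vartheta=\kappa\dv(2\Lambda\vartheta+\sigma e)$. Test with $\vartheta$ and use $2\int\vartheta\dv(\Lambda\vartheta)=\int\vartheta^2\dv\Lambda$. By \eqref{Lam} and \eqref{sig},
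\begin{equation}\label{e2}
\frac d{dt}\|\vartheta\|^2\le\frac{C_0}t\|\vartheta\|^2+C_0\kappa\|\nabla\xi\|^2+\frac{C_0L^2}t\|\xi\|^2 .
\end{equation}

\emph{The cancellation.} Darcy's law gives
\[
\xi\cdot\nabla u^a=-\nabla^2p^a\,\xi+(\xi\cdot G)e,\qquad v=(I-\mathbb P)(re)-re .
\]
In the sum, the two singular vertical terms combine to $-r^\flat e$. Thus \eqref{xi} becomes
\begin{equation}\label{xi2}
\mathcal D\xi+\nabla^2p^a\,\xi=(I-\mathbb P)(re)-r^\flat e+\kappa\mathcal B\xi .
\end{equation}
We test this equation with $\xi$. Put $\psi=e\cdot(I-\mathbb P)\xi$. By Plancherel's theorem, $\|\psi\|\le\|\xi\|$ and $\|\nabla\psi\|\le\|\vartheta\|$. Since $|\rho^a|\le2$,
\[
\int\xi\cdot(I-\mathbb P)(re)=\int r^\flat\psi+\int\rho^a\dv(\psi\xi)
\le\|r^\flat\|\|\xi\|+4\|\xi\|\|\vartheta\| .
\]
Integration by parts, \eqref{Lam} and \eqref{sig} give
\[
\kappa\int\mathcal B\xi\cdot\xi\le\frac\kappa2\|\nabla\xi\|^2+\frac{C_0}t\|\xi\|^2 .
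\]
Using \eqref{semi} in \eqref{xi2}, we conclude that
\begin{equation}\label{e3}
\frac d{dt}\|\xi\|^2+\kappa\|\nabla\xi\|^2\le\frac{C_0}t\bigl(\|\xi\|^2+\|r^\flat\|^2\bigr)+8\|\xi\|\|\vartheta\| .
\end{equation}

\emph{Conclusion.} Let $E=\|\xi\|^2+L^{-2}\|\vartheta\|^2+\|r^\flat\|^2$. We have $(L^{-2})'=L^{-3}/t$, and $L$ is large. Combining \eqref{e1}, \eqref{e2} and \eqref{e3} gives
\[
E'\le C_0(t^{-1}+L)E,\qquad E(s)=\|r(s)\|^2 .
\]
Since $t/s\le\delta(s)^{-2}$ and $L$ decreases, $\int_s^t(\tau^{-1}+L)\,d\tau\le(2+T)L(s)$. So $E(t)\le\delta(s)^{-C_0(2+T)}\|r(s)\|^2$. Finally, $\|r\|\le C_0\delta^{-1}E^{1/2}$, which proves the proposition.
\end{proof}

\section{Complete expansion and sharp convergence}\label{s6}

\begin{proof}[Proof of Theorem~\ref{t3}]
Fix integers $m>d/2+1$ and $\nu\ge K+1$. We first show that, for all sufficiently large $n$ and then all sufficiently small $\kappa$,
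\begin{equation}\label{goal}
\|\rho^\kappa-\rho^a\|_{H^m}\le\delta^\nu,\qquad\|\rho^\kappa-\rho^a\|_{L^1}\le C\delta^{\nu-1}.
\end{equation}

For $s>0$, let $\rho^a+r_s$ be the exact solution with $r_s(s)=0$. Then $r=r_s$ satisfies
\[
\mathcal Dr-v\cdot G=-\mathcal R-v\cdot\nabla r,\qquad v=-\mathbb P(re).
\]
It is smooth as long as its $H^m$ norm is bounded. Consider the maximal interval starting at $s$ on which $\|r\|_{H^m}\le\delta^\nu$. There $\|v\cdot\nabla r\|\le C\delta^\nu\|r\|$. Duhamel's formula, Proposition~\ref{plin} and \eqref{res} give
\[
\|r(t)\|\le C_n\int_s^t\delta(\tau)^{n+1-K}\frac{d\tau}\tau+C\int_s^t\|r(\tau)\|\,d\tau .
\]
For $n\ge K$, Gronwall's inequality yields $\|r(t)\|\le C_n\delta(t)^{n+1-K}$.

To recover the $H^m$ norm, write the equation as
\[
r_t-\kappa\Delta r=-\dv(u^ar+v\rho^a+vr)-\mathcal R .
\]
Below, the exponents $K_i$ are independent of $n$. By Sobolev embedding, the $W^{m,\infty}$ norms of $u^a$ and $\rho^a$ are at most $C_n\delta^{-K_1}$. Also $\kappa^{-1}+t^{-1}\le C\delta^{-2}$. Since $H^m$ is an algebra and $\|r\|_{H^m}\le1$,
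\[
\frac d{dt}\|r\|_{H^m}^2+\kappa\|\nabla r\|_{H^m}^2\le C_n\delta^{-K_2}\|r\|_{H^m}^2+\|\mathcal R\|_{H^m}^2 .
\]
Use $\|r\|_{H^m}^2\le\epsilon\|\nabla r\|_{H^m}^2+C\epsilon^{-m}\|r\|^2$ with $\epsilon=\kappa\delta^{K_2}/C_n$. Together with the $L^2$ bound and \eqref{res}, this gives
\[
\|r(t)\|_{H^m}\le C_n\delta(t)^{n-K_3}.
\]
For $n\ge K_3+\nu+1$ and small $\kappa$, the right side is at most $\frac12\delta^\nu$. So the bootstrap bound holds on all of $[s,T_*]$, uniformly in $s$.

The equation can also be written as $r_t+(u^a+v)\cdot\nabla r-\kappa\Delta r=v\cdot G-\mathcal R$. Since $\|G\|\le C\delta^{-1/2}$,
\[
\|r(t)\|_{L^1}\le\int_s^t\bigl(\|v\|\|G\|+\|\mathcal R\|_{L^1}\bigr)\,d\tau\le C\delta(t)^{\nu-1}.
\]

Now fix $\kappa$ and let $s\to0$. Both $\rho^\kappa(s)$ and $\rho^a(s)$ approach the initial datum in $L^2$. By \eqref{crude}, $r_s(t)\to\rho^\kappa(t)-\rho^a(t)$ in $L^2$. Lower semicontinuity proves \eqref{goal}.

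For $j\ge1$, the term $\delta^j\varrho_j$ has size $O(\delta^{j+1/q})$ in $L^q$ and $O(\delta^{j+1/2-m})$ in $H^m$. Given any order $n$, apply \eqref{goal} to a longer sum with $\nu$ large, and discard the extra terms. This gives \eqref{exp}. Finally, \eqref{goal} bounds $u^\kappa-u^a$ in $L^\infty$, and \eqref{hess} applied to each profile gives \eqref{uexp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
By \eqref{exp} with $n=0$ and the substitution $y=h+\delta z$,
\[
\|\rho^\kappa-\rho^0\|_{L^q}=\delta^{1/q}\Bigl(\|\varrho_0-\one_{\{z<0\}}\|_{L^q(dx\,dz)}+O(\delta)\Bigr).
\]
The norm on the right is bounded above by \eqref{mu}. It is bounded below by a positive constant, because $\varrho_0$ is uniformly Lipschitz in $z$ while $\one_{\{z<0\}}$ has a unit jump. This proves \eqref{rate}. Estimate \eqref{urate} follows since $\mathbb P$ is an orthogonal projection.
\end{proof}

\end{document}
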